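\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\title{Cone deformations and obstructions to bending\\ hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{minipage}{12cm}
\small

\noindent{\bf Abstract}

\vskip 0.5\baselineskip
\noindent Johnson and Millson showed that the space of flat conformal structures on a closed hyperbolic manifold of dimension at least $4$ can be singular at the hyperbolic structure. Their obstruction is quadratic and vanishes identically in dimension $3$. We prove that singularities occur in dimension $3$ nevertheless. Every closed arithmetic $3$-manifold containing a totally geodesic surface has a finite cover with two totally geodesic surfaces which can be bent separately, but not together. The obstruction is cubic, and it measures the twist of the intersection curves when a cone angle is opened along them. The same result holds for anti-de Sitter deformations, and the number of dimensions lost can be arbitrarily large.

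\vskip 0.5\baselineskip
\noindent{\bf Résumé}

\vskip 0.5\baselineskip
\noindent Johnson et Millson ont montré que l'espace des structures conformes plates d'une variété hyperbolique fermée de dimension au moins $4$ peut être singulier en la structure hyperbolique. Leur obstruction est quadratique et s'annule en dimension $3$. Nous montrons que des singularités apparaissent pourtant dans cette dimension. L'obstruction est cubique, et mesure la torsion de certaines géodésiques fermées sous une déformation conique.

\end{minipage}

\section{Introduction}

In their 1987 article \cite{JM}, Johnson and Millson study the flat conformal structures close to the hyperbolic one on a closed hyperbolic manifold $M=\H^n/\Gamma$, $n\geq3$. These structures correspond to the deformations of the inclusion of $\Gamma$ in $SO(n+1,1)$, and their first-order variations form the space $H^1(\Gamma;\R^{n,1})$. Each closed embedded totally geodesic hypersurface $\Sigma$ defines a \emph{bending class} $u_\Sigma$ in this space. Such a class is \emph{integrable}, meaning that it is the velocity of a $C^1$ path of representations. Disjoint hypersurfaces can be bent simultaneously, but intersecting ones may interfere:

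\begin{Thm}[Johnson--Millson, \cite{JM}]\mbox{}\\
For $n\geq 4$, there exist closed hyperbolic $n$-manifolds carrying non-integrable linear combinations of bending classes. Their conformal deformation space is singular at the hyperbolic structure.
\end{Thm}

The proof uses the cup product with values in $H^2(\Gamma;\mathfrak{so}(n,1))$. For $n=3$ this group is zero, by Calabi--Weil rigidity and Poincaré duality, so every infinitesimal deformation extends to the second order. As far as we know, it has remained open whether every such deformation is integrable; we refer to \cite{Scannell} and to the survey \cite{Kap2} for background. Kapovich \cite{Kap1} proved smoothness for cocompact reflection groups. Apanasov \cite{Apanasov} and Tan \cite{Tan} constructed deformations that are not ordinary bendings, and Bart and Scannell \cite{BS} showed that Apanasov's cocycle is a sum of three bending cocycles. Non-quadratic singularities were found by Kapovich and Millson \cite{KM} for hyperbolic $3$-manifold groups, but at unitary or trivial representations. Non-integrable \emph{projective} deformations appear in the computations of \cite{CLT}; in that setting the space of quadratic obstructions need not vanish.

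This article answers the question in the negative. Throughout, $G$ denotes either $SO_0(4,1)$ or $SO_0(3,2)$, the second group governing four-dimensional anti-de Sitter spacetimes. We fix a closed orientable arithmetic hyperbolic $3$-manifold $M_0=\H^3/\Gamma_0$ containing a closed immersed totally geodesic surface. For instance, $\Gamma_0$ can be a torsion-free subgroup of finite index in the group of units of $x_1^2+x_2^2+x_3^2-\sqrt2\,x_0^2$ over $\mathbb Z[\sqrt2]$.

\begin{Thm}\label{thm:main}
There is a finite cover $M=\H^3/\Gamma$ of $M_0$ containing two closed embedded totally geodesic surfaces $\Sigma$ and $\Sigma'$, each with two components, such that $x\,u_\Sigma+x'u_{\Sigma'}$ is integrable in $G$ if and only if $xx'=0$.

In particular, $\Hom(\Gamma,G)$ is not a $C^1$ submanifold near the hyperbolic holonomy, and its singularity there is not quadratic. The same is true for every finite cover of $M$.
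\end{Thm}

The obstruction is the differential of a quartic form $Q$ on $H^1(\Gamma;\R^{3,1})$, defined in Section \ref{subsec:obstruction}. Our second result shows that this form is subject to no universal constraint.

\begin{Thm}\label{thm:universal}
For every $k\geq1$ there is a finite cover $M=\H^3/\Gamma$ of $M_0$ such that:
\begin{enumerate}
\item every real quartic form on $\R^k$ is the pull-back of $Q$ by a linear map $\R^k\to H^1(\Gamma;\R^{3,1})$;
\item the dimension of the space of deformations of $\Gamma$ in $G$, modulo conjugation, is at most $\dim H^1(\Gamma;\R^{3,1})-k$ at the hyperbolic holonomy.
\end{enumerate}
\end{Thm}

The method comes from the deformation theory of cone-manifolds, due to Hodgson and Kerckhoff \cite{HK}, Wei\ss{} \cite{Weiss} and Montcouquiol \cite{Mont}. There, a vanishing theorem implies that the cone angles can be varied freely and that they determine the other boundary parameters, among them the length and the twist of each singular edge. We use this principle to first order, at the angle $2\pi$. Bending along two surfaces produces, at the second order, a small rotation around each intersection curve. It must be cancelled by a cone deformation of $M$ with prescribed angles, and there is exactly one such deformation. The twists of the intersection curves are therefore imposed, whereas the third-order equation requires a weighted sum of these twists to vanish. We compute the twists approximately in suitable finite covers, and find that this sum can be made non-zero.

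Some natural problems are not solved here. Our manifolds are arithmetic and have many integrable directions, and we do not produce a manifold which is locally rigid in $G$ without being infinitesimally rigid. Nor do we describe the whole singularity, since $M$ may carry infinitesimal deformations other than those we construct.

\bigskip

Section 2 sets up the deformation theory, introduces $Q$, and expresses its values on bending classes in terms of cone deformations. Section 3 contains the computation of the twists, first in a model and then in finite covers of $M_0$. The two theorems are proved in Section 4.

\section{Deformation theory and cone deformations}

\subsection{Flat bundles and infinitesimal rigidity}

Let $V=\R^{3,1}$, and let $\H^3\subset V$ be the hyperboloid. We view $G$ as the identity component of the orthogonal group of $V\oplus\R e$, where $\<e,e\>=\varepsilon=\pm1$. Write $(a\wedge b)(x)=\<a,x\>b-\<b,x\>a$, and identify $v\in V$ with $v\wedge e$. The Lie algebra of $G$ then splits as
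$$\g=\h\oplus V,\qquad \h=\mathfrak{so}(3,1),\qquad [v,v']=\varepsilon\,v\wedge v'.$$
We equip $\g$ with the invariant form $B(Y,Y')=\frac12\mathrm{tr}(YY')$.

An element of $\h$ is a Killing field of $\H^3$, or equivalently a vector field $Y=(a_0+a_1X+a_2X^2)\partial_X$ on the Riemann sphere. Let $b$ be the complex bilinear form with $b(Y,Y)=a_1^2-4a_0a_2$. The restriction of $B$ to $\h$ is $\Re b$: both forms are invariant, and they agree on the span of the translation $X\partial_X$ and the rotation $iX\partial_X$. Polarization gives
\begin{equation}\label{eq:eval}
b\big((X-\zeta)^2\partial_X,\,Y\big)=-2\,Y(\zeta).
\end{equation}

Let $M=\H^3/\Gamma$ be closed and oriented. Denote by $\E$ and $\V$ the flat bundles over $M$ with fibers $\h$ and $V$, endowed with their canonical metrics, which lift to metrics invariant under the isometries of $\H^3$. The symbol $\|\cdot\|$ stands for the $L^2$ norm. We need Calabi--Weil rigidity in its quantitative form.

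\begin{Thm}[Infinitesimal rigidity, \cite{MM}; see also \cite{HK}]\mbox{}\\
There is a constant $C_0$, independent of $M$, such that $\|w\|^2\leq C_0^2\,(\|dw\|^2+\|d^*w\|^2)$ for all $w\in\Omega^1(M;\E)$.
\end{Thm}

Thus $H^1(M;\E)=0$, and $H^2(M;\E)=0$ by Poincaré duality. Choosing the coclosed primitive, we obtain:

\begin{Cor}\label{cor:primitive}
Every closed form $\beta\in\Omega^2(M;\E)$ has a primitive $w$, unique up to an exact form, and one can choose $w$ with $\|w\|\leq C_0\|\beta\|$.
\end{Cor}

For two closed $\E$-valued $2$-forms we may therefore define a linking number
$$\Lambda(\beta,\beta')=\int_M B(w\wedge\beta'),\qquad dw=\beta.$$
By Stokes' formula, it does not depend on the choice of $w$ and it is symmetric.

\subsection{The cubic obstruction}\label{subsec:obstruction}

For $\g$-valued $1$-forms, the bracket $[u,u']$ is symmetric in $u$ and $u'$, the expression $B(u\wedge[u',u''])$ is symmetric in its three arguments, and $[u,[u,u]]=0$. If $u\in\Omega^1(M;\V)$ is closed, then $[u,u]$ is a closed $\E$-valued $2$-form. We set
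$$Q(u)=\Lambda([u,u],[u,u]).$$
This number does not depend on $\varepsilon$. The differential of $Q$ on the space of closed forms is
\begin{equation}\label{eq:dQ}
dQ_u(u')=4\,\Lambda([u,u],[u,u']).
\end{equation}

\begin{Lem}
The number $Q(u)$ depends only on the class of $u$ in $H^1(M;\V)=H^1(\Gamma;\R^{3,1})$.
\end{Lem}

\begin{proof}
For a section $\phi$ of $\V$ we have $[u,d\phi]=d[\phi,u]$. Hence
$$dQ_u(d\phi)=4\int_M B([\phi,u]\wedge[u,u])=4\int_M B\big(\phi,[u,[u,u]]\big)=0$$
for every closed $u$.
\end{proof}

We now recall Kuranishi's local model of the representation variety, see \cite{GM1,GM2}. Let $\Pi$ be the harmonic projection and $\Delta^{-1}$ the Green operator, for the orthogonal sum $\E\oplus\V$. For a small harmonic $1$-form $a$, the equation
$$A=a-\tfrac12\,d^*\Delta^{-1}[A,A]$$
has a unique small solution $A(a)$, analytic in $a$. Put
$$\Phi(a)=\tfrac12\,\Pi[A(a),A(a)],\qquad \K=\Phi^{-1}(0).$$
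The connection $d+A(a)$ is flat exactly when $a\in\K$. Since $\Gamma$ fixes no non-zero vector of $\g$, the germ of $\Hom(\Gamma,G)$ at the hyperbolic holonomy is analytically isomorphic to $(G,1)\times(\K,0)$. The projection to $\K$ sends the velocity of a path to its cohomology class. The germ $\K$ is what we call the space of deformations modulo conjugation. It lies in $H^1(M;\E\oplus\V)=H^1(M;\V)$.

We extend $\Phi$ holomorphically to a neighborhood of $0$ in $H^1(M;\V)\otimes\C$, and call its zero set $\K_\C$.

\begin{Prop}\label{prop:cubic}
The map $\Phi$ vanishes to order at least $3$ at the origin. If $a_j\in\K_\C\setminus\{0\}$, $a_j\to0$ and $a_j/|a_j|\to a$, then $dQ_a=0$. In particular, every integrable class $a$ satisfies $Q(a)=0$.
\end{Prop}

\begin{proof}
Let $a$ be harmonic, hence $\V$-valued. The form $[a,a]$ is closed and $\E$-valued, so it is exact. It follows that $\Pi[a,a]=0$ and that $A(a)=a-\frac12w+O(|a|^3)$, where $dw=[a,a]$. Therefore
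$$\Phi(a)=\Phi_3(a)+O(|a|^4),\qquad \Phi_3(a)=-\tfrac12\,\Pi[a,w].$$
The form $[a,w]$ is closed, because $[a,[a,a]]=0$. For every closed $\V$-valued $1$-form $a'$, Equation \eqref{eq:dQ} then gives
$$\int_M B\big(a'\wedge\Phi_3(a)\big)=-\frac12\int_M B(w\wedge[a,a'])=-\frac18\,dQ_a(a').$$
Dividing $\Phi(a_j)=0$ by $|a_j|^3$ and passing to the limit yields $\Phi_3(a)=0$, so $dQ_a=0$. A non-zero integrable class is the velocity of a path in $\K$, hence a multiple of such a limit. The last assertion follows from Euler's identity $dQ_a(a)=4Q(a)$.
\end{proof}

\subsection{Bending classes and cone angles}\label{subsec:bending}

Around an oriented geodesic $g$ of $\H^3$ we use cylindrical coordinates, in which the metric is
$$dr^2+\sinh(r)^2d\varphi^2+\cosh(r)^2dz^2.$$
They are normalized so that, when $g$ goes from $0$ to $\infty$, the normal ray through a point ends at $\zeta=e^{z+i\varphi}$. We orient $\H^3$ by $dr\wedge d\varphi\wedge dz$. The unit translation along $g$ and the unit rotation around $g$ are $\xi_g=\partial_z$ and $J_g=\partial_\varphi=i\xi_g$.

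Let $\tau$ be a $2$-form on the $(r,\varphi)$-plane, with integral $1$ and support in a small disc around the origin. We put
$$\beta_g=\tau\otimes J_g.$$
Suppose that $g$ covers a simple closed geodesic $c$ of $M$ whose holonomy is a pure translation. Then $\beta_g$ descends to a closed $\E$-valued $2$-form $\beta_c$ supported in a tube around $c$. Reversing $g$ changes the signs of both $\tau$ and $J_g$, so no orientation of $c$ is needed. For pairwise disjoint geodesics $c_1,\ldots,c_n$ of this kind, with disjoint tubes, we define the \emph{twist matrix}
$$\Lambda_{ab}=\Lambda(\beta_{c_a},\beta_{c_b}).$$

\begin{Lem}\label{lem:indep}
The twist matrix does not depend on the choice of the forms $\tau$.
\end{Lem}

\begin{proof}
Changing $\tau$ adds to $\beta_{c_a}$ a term $d(\alpha\otimes J)$, where $\alpha$ is a compactly supported $1$-form on the disc. Its linking number with $\beta_{c_b}$ is $\int B(\alpha\otimes J\wedge\beta_{c_b})$. If $b\neq a$, the supports are disjoint. If $b=a$, the integrand is a $3$-form pulled back from the disc. In both cases it vanishes.
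\end{proof}

Here is the geometric meaning of this matrix. Outside the tubes, a primitive $w$ of $\beta_{c_a}$ is closed, so it is an infinitesimal deformation of the hyperbolic structure. Its period is $J$ on the meridian of $c_a$ and zero on the other meridians. It is thus the infinitesimal cone deformation which opens a unit angle along $c_a$, and Corollary \ref{cor:primitive} expresses its existence and uniqueness. Since $B(w,J)=-\Im b(w,\xi)$, the entry $\Lambda_{ab}$ is the opposite of the resulting variation of the twist of $c_b$. These variations are also the ones that govern the Chern--Simons invariant in \cite{NZ,Yoshida}.

\medskip

Let now $S\subset M$ be a closed, connected, embedded, two-sided totally geodesic surface. Its unit normal $\nu$ extends to a parallel section of $\V$ near $S$, and $y=\<x,\nu\>$ is a function vanishing on $S$. Choose a smooth function $\chi$ which goes from $0$ to $1$ in a very short interval around $0$, and is constant on each side of it. The bending class of $S$ is represented by
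$$u_S=d(\chi(y))\otimes\nu.$$
For a disconnected surface $\Sigma$, the form $u_\Sigma$ is the sum of the forms of the components, taken with disjoint supports. It satisfies $du_\Sigma=0$ and $[u_\Sigma,u_\Sigma]=0$. So $d+tu_\Sigma$ is flat for all $t$, and the class of $u_\Sigma$ is integrable.

\begin{Prop}\label{prop:Qbend}
Let $S_1,S_1',\ldots,S_n,S_n'$ be surfaces as above. Assume that $S_a$ and $S_a'$ meet along a single closed geodesic $c_a$, at an angle $\theta_a\in(0,\pi)$, and that there is no other intersection. Then
$$Q\Big(\sum_a x_au_{S_a}+x_a'u_{S_a'}\Big)=4\sum_{a,b}\sin\theta_a\,\sin\theta_b\;\Lambda_{ab}\;x_ax_a'\,x_bx_b'.$$
\end{Prop}

\begin{proof}
The holonomy of $c_a$ fixes the two normals $\nu$ and $\nu'$, so it is a pure translation. Near $c_a$, we can choose the cylindrical coordinates so that
$$y=\sinh r\cos\varphi,\qquad y'=\sinh r\cos(\varphi-\theta_a),\qquad \nu\wedge\nu'=\sin\theta_a\,J.$$
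The form $\tau=d(\chi(y))\wedge d(\chi(y'))$ is pulled back from the $(r,\varphi)$-plane and has integral $1$. Hence $[u_{S_a},u_{S_a'}]=\varepsilon\sin\theta_a\,\beta_{c_a}$. All the other brackets vanish when the supports are thin enough. The combination $u$ in the statement therefore satisfies
$$[u,u]=2\varepsilon\sum_a\sin\theta_a\,x_ax_a'\,\beta_{c_a},$$
and we conclude with Lemma \ref{lem:indep}.
\end{proof}

\section{Twists of closed geodesics}

We wish to find covers of $M_0$ to which Proposition \ref{prop:Qbend} applies and in which the twist matrix is known up to a small error. We first solve $dw=\beta_g$ explicitly in $\H^3$. We then construct covers in which this solution can be cut off far from the geodesic. The error is controlled by the uniform constant of Corollary \ref{cor:primitive}.

\subsection{The model deformation}

Let $g$ go from $0$ to $\infty$. On $\H^3\setminus g$, with $\zeta=e^{z+i\varphi}$, consider the closed $\h$-valued $1$-form
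$$\omega=-\frac1{4\pi}\,\frac{(X-\zeta)^2}{\zeta}\,\partial_X\otimes\frac{d\zeta}{\zeta}.$$
It is invariant under the translations along $g$ and the rotations around $g$. The parabolic field $\zeta^{-1}(X-\zeta)^2\partial_X$ fixes the endpoint of the normal ray, so its norm decreases like $e^{-r}$ along that ray. We also have $|d\zeta/\zeta|^2=\cosh(r)^{-2}+\sinh(r)^{-2}$. Hence
\begin{equation}\label{eq:decay}
|\omega|\leq Ce^{-2r}\qquad\mbox{for } r\geq1.
\end{equation}

\begin{Lem}\label{lem:model}
Suppose that $\tau$ is supported in $\{r<r_0\}$. Then $\beta_g$ has a smooth primitive $w_g$ on $\H^3$ which is invariant under the translations along $g$, equals $\omega$ for $r\geq r_0$, and satisfies $B(w_g\wedge\beta_g)=0$.
\end{Lem}

\begin{proof}
Expanding the square gives
$$\omega=\frac{dz+i\,d\varphi}{2\pi}\otimes\xi_g+d\sigma,\qquad \sigma=\frac1{4\pi}\Big(\frac{X^2}{\zeta}-\zeta\Big)\partial_X.$$
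The section $\sigma$ is invariant under translations, and $b(\sigma,\xi_g)=0$. Let $\alpha$ be a primitive of $\tau$ on the $(r,\varphi)$-plane, equal to $d\varphi/2\pi$ for $r\geq r_0$. Let $\chi_0(r)$ vanish near $0$ and be equal to $1$ for $r\geq r_0$. The form
$$w_g=\Big(\frac{dz}{2\pi}+i\alpha\Big)\otimes\xi_g+d(\chi_0\sigma)$$
is a primitive of $\beta_g$ with the first two properties. Finally $B(w_g,J_g)=-\alpha$, and $\alpha\wedge\tau=0$.
\end{proof}

Let $g'$ be a second geodesic. Assume that its closure in the closed ball $\overline{\H^3}$ misses the closure of some plane $P\supset g$. Its endpoints $p$ and $q$ then lie in an open half-plane of $\C$ whose boundary passes through $0$. With the principal value $s=\log(q/p)$, we put
\begin{equation}\label{eq:lambda}
\lambda(g,g')=-\frac1{2\pi}\,\Im\Big(s\coth\frac s2\Big)=-\frac{\Im(s^2)}{12\pi}+O(|s|^4).
\end{equation}
This is a continuous function of the cross-ratio $q/p$ of the four endpoints, and it is symmetric in $g$ and $g'$.

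\begin{Lem}\label{lem:riera}
If $\beta_{g'}$ is supported in a tube disjoint from $P$, then $\int_{\H^3}B(\omega\wedge\beta_{g'})=\lambda(g,g')$.
\end{Lem}

\begin{proof}
The distance to $g$ grows linearly along $g'$, so the integral converges absolutely by \eqref{eq:decay}. Orient $g'$ from $p$ to $q$. Then $\xi_{g'}=\frac{(X-p)(X-q)}{p-q}\,\partial_X$, and \eqref{eq:eval} gives
$$b(\omega,\xi_{g'})=\frac1{2\pi}\,\frac{(\zeta-p)(\zeta-q)}{p-q}\,\frac{d\zeta}{\zeta^2}.$$
Consider a curve of the tube on which the coordinates $(r,\varphi)$ relative to $g'$ are constant. Its image under $\zeta$ goes from $p$ to $q$ inside the half-plane. The integral of the above form along this curve is therefore
$$\frac1{2\pi}\Big(\frac{q+p}{q-p}\log\frac qp-2\Big)=\frac1{2\pi}\Big(s\coth\frac s2-2\Big).$$
It remains to use $B(\omega,J_{g'})=-\Im b(\omega,\xi_{g'})$ and to integrate against $\tau$.
\end{proof}

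For real $s$, the expression $s\coth(s/2)-2$ is the summand in Riera's formula for the Weil--Petersson product of two length gradients \cite{Riera}. What matters here is its imaginary part, which does not vanish for a general pair of skew geodesics.

\subsection{Construction of finite covers}

A plane of $\H^3$ is called \emph{periodic} if its stabilizer in $\Gamma_0$ acts cocompactly on it. There is one such plane by assumption. The commensurator of $\Gamma_0$ is dense in $PSL(2,\C)$ by arithmeticity \cite{MR}, so the periodic planes are dense in the space of all planes.

A \emph{cross} is a pair of planes meeting along a geodesic, called its axis. Two crosses are \emph{separated} if the closures in $\overline{\H^3}$ of the unions of their planes are disjoint. Compact immersed totally geodesic surfaces meet along closed geodesics. So, when both planes of a cross are periodic, $\Gamma_0$ contains a non-trivial pure translation along the axis.

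We shall use subgroup separability in the following two equivalent forms.

\begin{Thm}[Separability, \cite{Agol}; see \cite{Scott} for the second form]\label{thm:LERF}\mbox{}\\
Let $H\subset\Gamma_0$ be finitely generated. Then $H$ is an intersection of finite index subgroups of $\Gamma_0$. For every compact subset of $\H^3/H$, there is a finite index subgroup $\Gamma\supset H$ such that the covering $\H^3/H\to\H^3/\Gamma$ is injective on this subset.
\end{Thm}

The next lemma is a combination argument of Klein--Maskit type; general results of this kind can be found in \cite{BC}. We give the proof because we need the distance estimate.

\begin{Lem}\label{lem:pingpong}
Let $(P_a,P_a')$, $1\leq a\leq n$, be pairwise separated crosses of periodic planes, with axes $g_a$. For every large enough $L$, there exist pure translations $\gamma_a\in\Gamma_0$ along $g_a$, of lengths $L_a\in[L,2L]$, and a finitely generated subgroup $H\subset\Gamma_0$ containing them, such that:
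\begin{enumerate}
\item the planes project to $2n$ closed embedded two-sided surfaces $S_a,S_a'$ in $\H^3/H$, whose only intersections are the simple closed geodesics $c_a=S_a\cap S_a'=g_a/\<\gamma_a\>$;
\item $d(g_a,hg_b)>L/3$ for all $a,b$ and all $h\in H\setminus\<\gamma_a\>\<\gamma_b\>$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $\gamma_a$ we take a suitable power of a fixed pure translation along $g_a$. The elements $f\in\Gamma_0$ such that $d(g_a,fg_a)\leq2L$ form finitely many double cosets of $\<\gamma_a\>$. By Theorem \ref{thm:LERF}, some finite index subgroup of $\Gamma_0$ contains $\gamma_a$ and avoids all these double cosets except $\<\gamma_a\>$ itself. Let $F_a$ (resp.~$F_a'$) consist of the elements of this subgroup which preserve $P_a$ (resp.~$P_a'$) and each of its sides. These two groups are cocompact on their planes and contain $\gamma_a$. We set $H_a=\<F_a,F_a'\>$ and $H=\<H_1,\ldots,H_n\>$.

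\medskip

Step 1: a single cross. We drop the index $a$ on everything but $H_a$. Let $U$ be the set of points whose orthogonal projection to $P$ is at distance more than $L$ from $g$, and define $U'$ likewise from $P'$. In suitable cylindrical coordinates,
$$U=\{\tanh r\,|\cos\varphi|>\tanh L\},\qquad U'=\{\tanh r\,|\cos(\varphi-\theta)|>\tanh L\},$$
where $\theta$ is the angle of the cross. For large $L$, the set $U$ misses $U'\cup P'$, and $U'$ misses $P$. If $f\in F\setminus\<\gamma\>$, then $d(g,fg)>2L$, so $f$ maps the complement of $U$ into $U$. The same holds for $F'$ and $U'$.

Every $h\in H_a\setminus\<\gamma\>$ is a word whose letters lie alternately in $F\setminus\<\gamma\>$ and $F'\setminus\<\gamma\>$. Such a word sends any set avoiding the region ($U$ or $U'$) of its last letter into the region of its first letter. We draw three consequences.
\begin{itemize}
\item If $h\in H_a\setminus F$, then $hP\cap P=\emptyset$. Indeed, we may remove a first and a last letter lying in $F$. The remaining word begins and ends in $F'$, so it sends $P$ into $U'$. The same statement holds for $F'$ and $P'$.
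\item If $h\in H_a\setminus FF'$, then $hP'\cap P=\emptyset$. Indeed, we may remove a first letter in $F$ and a last letter in $F'$, and the remaining word sends $P'$ into $U'$. If on the contrary $h=ff'\in FF'$, then $hP'\cap P=fg$.
\item Every $H_a$-translate of $P$ or $P'$ is contained in $P\cup P'\cup U\cup U'$.
\end{itemize}

\medskip

Step 2: several crosses. Fix, independently of $L$, pairwise disjoint compact neighborhoods $O_a\subset\overline{\H^3}$ of the closures of the crosses, and an origin $o_a\in g_a$ for the coordinate $z_a$. Let
$$Y_a=U_a\cup U_a'\cup\{|z_a|\geq L_a/2\}.$$
By Step 1, every non-trivial element of $H_a$ maps the complement of $Y_a$ into $Y_a$. The points of $Y_a$ are at distance at least $L/2$ from $o_a$. As $L\to\infty$, they accumulate only on the circles at infinity of $P_a$ and $P_a'$. So for large $L$ we have $Y_a\subset O_a$, and all the $H_a$-translates of $P_a$ and $P_a'$ lie in $O_a$.

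Call $h_1\cdots h_j$ a reduced word if $h_i\in H_{a_i}\setminus\{1\}$ and $a_i\neq a_{i+1}$. Such a word maps $O_b\cap\H^3$ into $Y_{a_1}$ whenever $b\neq a_j$.

Consider a plane $P$ of the $a$-th cross, a plane $P^*$ of the $b$-th cross, and $h\in H$. Write $h=h'h''h'''$, where $h'\in H_a$, $h'''\in H_b$, and $h''$ is either trivial or a reduced word which neither begins in $H_a$ nor ends in $H_b$. Then $h'^{-1}P\subset O_a$ and $h'''P^*\subset O_b$. It follows that $hP^*$ misses $P$, unless $a=b$ and $h''$ is trivial, in which case $h\in H_a$. Together with Step 1, this proves the first assertion.

\medskip

Step 3: distances. Let $h\notin\<\gamma_a\>\<\gamma_b\>$. Multiplying by powers of $\gamma_a$ on the left and of $\gamma_b$ on the right, we can assume that $h=h_1\cdots h_j$ is reduced, with $h_1\notin\<\gamma_a\>$ and $h_j\notin\<\gamma_b\>$. Then $h_jg_b\subset Y_{a_j}$. This is clear if $a_j\neq b$, and it follows from Step 1 if $a_j=b$, because $g_b$ misses $U_b\cup U_b'$. Hence $hg_b\subset Y_{a_1}$.

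If $a_1=a$, Step 1 shows more precisely that $hg_b\subset U_a\cup U_a'$, which is at distance at least $L$ from $g_a$. Suppose that $a_1\neq a$. The orthogonal projection to $g_a$ is bounded on $O_{a_1}\cap\H^3$, so every point $x$ of this set satisfies $d(x,g_a)\geq d(x,o_{a_1})-C$, with $C$ independent of $L$. Thus $d(g_a,hg_b)\geq L/2-C$, which is larger than $L/3$ for large $L$.
\end{proof}

\subsection{The twist matrix of the covers}

\begin{Prop}\label{prop:twist}
Let $(P_a,P_a')$, $1\leq a\leq n$, be pairwise separated crosses of periodic planes, with axes $g_a$, and let $\eta>0$. There is a finite cover $M$ of $M_0$ in which these planes project to surfaces satisfying the hypotheses of Proposition \ref{prop:Qbend}, and whose twist matrix satisfies
$$|\Lambda_{aa}|\leq\eta,\qquad |\Lambda_{ab}-\lambda(g_a,g_b)|\leq\eta\quad\mbox{for } a\neq b.$$
\end{Prop}

\begin{proof}
Choose $r_0$ so small that the $r_0$-neighborhoods of the axes are disjoint from each other and from the planes of the other crosses. Fix forms $\beta_{g_a}$ supported in these neighborhoods. In this proof, the constants $C$ depend on these choices but not on $L$.

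Apply Lemma \ref{lem:pingpong} with $L$ large, and put $R=L/6$. By its second assertion, the closed tube of radius $R$ around $g_a$, divided by $\<\gamma_a\>$, embeds in $\H^3/H$; we call its image $T_a$. Theorem \ref{thm:LERF} provides a finite cover $M$ of $M_0$ in which the union of all the surfaces and all the tubes $T_a$ embeds. The hypotheses of Proposition \ref{prop:Qbend} hold in $M$. The tubes of radius $r_0$ are embedded and disjoint, so by Lemma \ref{lem:indep} we can compute the twist matrix with the chosen forms.

Fix $a$. Let $\psi$ be a function of the distance $r$ to $g_a$, equal to $1$ for $r\leq R-1$ and to $0$ near $r=R$ and beyond, with $|\psi'|\leq2$. The form $\psi w_{g_a}$ descends to $T_a$ and extends by zero to $M$. We have
$$d(\psi w_{g_a})=\beta_{c_a}+\delta,\qquad \delta=d\psi\wedge\omega.$$
The form $\delta$ is closed, and it is supported in a shell of volume at most $CLe^{2R}$. By \eqref{eq:decay}, $\|\delta\|\leq C\sqrt L\,e^{-R}$. Corollary \ref{cor:primitive} gives a primitive $v$ of $\delta$ with $\|v\|\leq C\sqrt L\,e^{-R}$. Now $\psi w_{g_a}-v$ is a primitive of $\beta_{c_a}$, and $\|\beta_{c_b}\|\leq C\sqrt L$ for all $b$. Therefore
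\begin{equation}\label{eq:error}
\Big|\Lambda_{ab}-\int_{T_a}\psi\,B(w_{g_a}\wedge\beta_{c_b})\Big|\leq CL\,e^{-L/6}.
\end{equation}

If $b=a$, the integral vanishes by Lemma \ref{lem:model}. Suppose that $b\neq a$. By Lemma \ref{lem:pingpong}, the only $H$-translates of $g_b$ that come within distance $R+r_0$ of $g_a$ are the geodesics $\gamma_a^jg_b$, and their $r_0$-neighborhoods are pairwise disjoint. The integral in \eqref{eq:error} thus unfolds to
$$\int_{\H^3}\psi\,B(\omega\wedge\beta_{g_b}),$$
where $\omega$ is the model form of $g_a$. In this expression only $\psi$ depends on $L$. By dominated convergence and Lemma \ref{lem:riera}, it tends to $\lambda(g_a,g_b)$ as $L\to\infty$. So every large enough $L$ gives the result.
\end{proof}

\section{Local deformations}

It remains to choose the crosses. The first one consists of the vertical planes over the real and imaginary axes, so that its axis $g$ goes from $0$ to $\infty$. Take $p=1+i$ and $q=pe^s$, where $s$ is small and has argument $-\pi/4$. The second cross consists of the hemispheres over two small orthogonal circles through $p$ and $q$, both contained in the open first quadrant. Let $g'$ be its axis. The two crosses are separated, and by \eqref{eq:lambda}
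$$\lambda_0:=\lambda(g,g')>0.$$

\begin{Prop}\label{prop:blocks}
Let $m\geq1$ and $\eta>0$. There is a finite cover $M$ of $M_0$ containing surfaces $S_a,S_a'$, $1\leq a\leq2m$, as in Proposition \ref{prop:Qbend}, such that
$$Q\Big(\sum_a x_au_{S_a}+x_a'u_{S_a'}\Big)=8\lambda_0\sum_{\mu=1}^m y_{2\mu-1}\,y_{2\mu}+\sum_{a,b}e_{ab}\,y_ay_b,$$
where $y_a=x_ax_a'$ and $|e_{ab}|\leq\eta$.
\end{Prop}

\begin{proof}
The four circles at infinity of the above configuration miss an open subset of the sphere. So a Möbius transformation can move them into an arbitrarily small disc around any given point. Take $m$ such copies, near $m$ distinct points, and number the crosses of the $\mu$-th copy $2\mu-1$ and $2\mu$. All the crosses are separated and have right angles, and $\lambda(g_{2\mu-1},g_{2\mu})=\lambda_0$. For two axes in different copies, the cross-ratio $q/p$ tends to $1$ as the discs shrink, so $\lambda$ tends to $0$.

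Separation is an open condition, and the angles and the numbers $\lambda(g_a,g_b)$ depend continuously on the planes. We can therefore replace the planes by periodic ones while changing these quantities as little as we wish. Propositions \ref{prop:twist} and \ref{prop:Qbend} now give the formula.
\end{proof}

We can now prove the two results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:blocks} with $m=1$ and $\eta=\lambda_0$. Put $\Sigma=S_1\cup S_2$ and $\Sigma'=S_1'\cup S_2'$. Each of these two surfaces is embedded, so the multiples of $u_\Sigma$ and of $u_{\Sigma'}$ are integrable. On the other hand,
$$Q(x\,u_\Sigma+x'u_{\Sigma'})=\Big(8\lambda_0+\sum_{a,b}e_{ab}\Big)(xx')^2\geq4\lambda_0\,(xx')^2.$$
By Proposition \ref{prop:cubic}, this class is not integrable when $xx'\neq0$.

Embed $\Hom(\Gamma,G)$ in a power of $G$ by means of a finite generating set. If it were a $C^1$ submanifold near the holonomy, the integrable classes would form a vector space, and we have just seen that they do not. Moreover, the ideal defining $\K$ in its Zariski tangent space is non-zero and contained in the cube of the maximal ideal. So the germ is not isomorphic to a cone defined by quadratic equations.

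Finally, in a cover of $M$ of degree $D$, the bending classes of the preimages of $\Sigma$ and $\Sigma'$ are the pull-backs of $u_\Sigma$ and $u_{\Sigma'}$. Primitives pull back to primitives, so the values of $Q$ are multiplied by $D$, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $N_1,\ldots,N_m$ be the monomials of degree $4$ in $X_1,\ldots,X_k$. We identify a quartic form with its vector of coefficients, and use the supremum norm on $\R^m$. Apply Proposition \ref{prop:blocks} with this $m$ and with $\eta=\lambda_0/m^2$.

Write each monomial as a product $N_\mu=X_{i_1}X_{i_2}X_{i_3}X_{i_4}$, the indices depending on $\mu$. For $t\in[-1,1]^m$, define a linear map $\iota_t:\R^k\to H^1(M;\V)$ by substituting
$$x_{2\mu-1}=t_\mu X_{i_1},\qquad x_{2\mu-1}'=X_{i_2},\qquad x_{2\mu}=X_{i_3},\qquad x_{2\mu}'=X_{i_4}$$
in $\sum_a x_au_{S_a}+x_a'u_{S_a'}$. Then
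$$Q\circ\iota_t=8\lambda_0\,t+E(t),$$
where $E$ is continuous and $|E(t)|\leq4m^2\eta=4\lambda_0$. Let $F$ be a quartic form with $|F|\leq4\lambda_0$. The map $t\mapsto(F-E(t))/8\lambda_0$ sends the cube $[-1,1]^m$ to itself, so it has a fixed point by Brouwer's theorem. At this point $Q\circ\iota_t=F$. Multiplying $\iota_t$ by a scalar, we obtain all quartic forms. This proves the first assertion.

For the second, choose $\iota$ with $Q\circ\iota=X_1^4+\cdots+X_k^4$. This polynomial has no critical point in $\C^k\setminus\{0\}$. Hence the complexification of $\iota$ is injective, and its image $W$ contains no non-zero critical point of $Q$. By Proposition \ref{prop:cubic}, the origin is isolated in $\K_\C\cap W$. A complex analytic germ which meets a $k$-dimensional linear subspace in an isolated point has codimension at least $k$. Therefore
$$\dim_\R\K\leq\dim_\C\K_\C\leq\dim H^1(\Gamma;\R^{3,1})-k.\qedhere$$
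\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{Apanasov} B.~Apanasov, \emph{Bending and stamping deformations of hyperbolic manifolds}, Ann. Global Anal. Geom. 8 (1990), 3--12.

\bibitem{BC} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008), 603--642.

\bibitem{BS} A.~Bart and K.~Scannell, \emph{A note on stamping}, Geom. Dedicata 126 (2007), 283--291.

\bibitem{CLT} D.~Cooper, D.~Long and M.~Thistlethwaite, \emph{Computing varieties of representations of hyperbolic 3-manifolds into $SL(4,\R)$}, Experiment. Math. 15 (2006), 291--305.

\bibitem{GM1} W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact Kähler manifolds}, Publ. Math. IHÉS 67 (1988), 43--96.

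\bibitem{GM2} W.~Goldman and J.~Millson, \emph{The homotopy invariance of the Kuranishi space}, Illinois J. Math. 34 (1990), 337--367.

\bibitem{HK} C.~Hodgson and S.~Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998), 1--59.

\bibitem{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkhäuser, 1987, 48--106.

\bibitem{Kap1} M.~Kapovich, \emph{Deformations of representations of discrete subgroups of $SO(3,1)$}, Math. Ann. 299 (1994), 341--354.

\bibitem{Kap2} M.~Kapovich, \emph{Kleinian groups in higher dimensions}, in: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkhäuser, 2008, 487--564.

\bibitem{KM} M.~Kapovich and J.~Millson, \emph{On the deformation theory of representations of fundamental groups of compact hyperbolic 3-manifolds}, Topology 35 (1996), 1085--1106.

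\bibitem{MR} C.~Maclachlan and A.~Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Grad. Texts in Math. 219, Springer, 2003.

\bibitem{MM} Y.~Matsushima and S.~Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. 78 (1963), 365--416.

\bibitem{Mont} G.~Montcouquiol, \emph{Deformations of hyperbolic convex polyhedra and cone-3-manifolds}, Geom. Dedicata 166 (2013), 163--183; arXiv:0903.4743.

\bibitem{NZ} W.~Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985), 307--332.

\bibitem{Riera} G.~Riera, \emph{A formula for the Weil--Petersson product of quadratic differentials}, J. Anal. Math. 95 (2005), 105--120.

\bibitem{Scannell} K.~Scannell, \emph{Infinitesimal deformations of some $SO(3,1)$ lattices}, Pacific J. Math. 194 (2000), 455--464.

\bibitem{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.

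\bibitem{Tan} S.~P.~Tan, \emph{Deformations of flat conformal structures on a hyperbolic 3-manifold}, J. Differential Geom. 37 (1993), 161--176.

\bibitem{Weiss} H.~Wei\ss{}, \emph{Local rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. 71 (2005), 437--506.

\bibitem{Yoshida} T.~Yoshida, \emph{The $\eta$-invariant of hyperbolic 3-manifolds}, Invent. Math. 81 (1985), 473--514.

\end{thebibliography}

\end{document}
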